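# Tameness and rigidity of elementary quasiconformal groups in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** A parabolic element of a quasiconformal group of the 3-sphere need not be quasiconformally conjugate to a Möbius transformation. We prove that it is always topologically conjugate to one. More generally, a uniformly quasiconformal group acting freely and properly discontinuously on $\mathbb R^3$ is topologically conjugate to a group of Euclidean isometries. The main step is to show that the quotient manifold is tame.

Finite generation of the group is part of the conclusion. It follows that every torsion-free elementary discrete quasiconformal group of the 3-sphere is topologically conjugate to a Möbius group.

## 1 Introduction

### 1.1 History and background

A *quasiconformal group* is a group of homeomorphisms of $S^n=\mathbb R^n\cup\{\infty\}$ which are all $K$-quasiconformal for one $K$. Gehring and Palka [6] asked whether such a group is quasiconformally conjugate to a group of Möbius transformations. Sullivan [23] and Tukia [25] proved this for $n=2$. For $n\ge3$ it is false. Tukia [26] gave the first counterexample, Martin [14] gave discrete ones, and Mayer [16] gave infinite cyclic ones. Freedman and Skora [4] found discrete quasiconformal groups of $S^3$ which are not even topologically conjugate to Möbius groups. Their examples have infinite limit sets.

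The basic theory of discrete quasiconformal groups is due to Gehring and Martin [5]. Such a group acts properly discontinuously off its limit set, and the limit set is empty only if the group is finite.

**Definition 1.1.** A discrete quasiconformal group is *elementary* if it has at most two limit points. An element of infinite order is *parabolic* or *loxodromic* according as the group it generates has one limit point or two.

Groups with two limit points are easy to understand topologically. They are virtually cyclic and act cocompactly on the complement of the two points [5]. With one limit point the quotient is usually noncompact, and its ends could be wild. Indeed, Kinoshita [13] constructed a homeomorphism of $\mathbb R^3$ which generates a free, properly discontinuous, orientation-preserving action of $\mathbb Z$ and is not conjugate to a translation. We ask whether a uniform bound on dilatation excludes this.

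**Problem.** *Is every parabolic element of a discrete quasiconformal group of $S^3$ topologically conjugate to a Möbius transformation? Is the same true of every torsion-free elementary group?*

The closest earlier results are those of Martin. He obtained a quasiconformal conjugacy for cocompact groups of $\mathbb R^n$ which are isomorphic to crystallographic groups [14]. He also obtained one for a class of groups, including infinite cyclic ones, which act by diffeomorphisms of the whole sphere, and so are differentiable at the limit point [15]. Mayer's examples are parabolic, so no such conclusion holds in general. To our knowledge the topological problem has remained open even for a single parabolic element.

### 1.2 Summary of results

We answer both questions affirmatively.

**Theorem 5.1.** *Let $G$ be a group of uniformly quasiconformal homeomorphisms of $\mathbb R^3$ acting freely and properly discontinuously. Then $G$ is topologically conjugate to a group of Euclidean isometries. In particular, $G$ is finitely generated and virtually abelian.*

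**Corollary 5.2.** *A parabolic element of a discrete quasiconformal group of $S^3$ is topologically conjugate to a translation if it preserves orientation, and to a glide reflection otherwise.*

**Corollary 5.3.** *A torsion-free elementary discrete quasiconformal group of $S^3$ is topologically conjugate to a Möbius group.*

**Corollary 5.4.** *A Riemannian 3-manifold whose universal cover is quasiconformally equivalent to Euclidean space is diffeomorphic to a complete flat manifold.*

By Mayer's examples, the conjugacies cannot be required to be quasiconformal. We do not treat groups with torsion.

An open 3-manifold is *tame* if it is the interior of a compact manifold. Our proof of tameness rests on the next two results.

**Theorem 1.2** (Tucker [24]). *Let $N$ be an open $P^2$-irreducible 3-manifold. Suppose that, for every compact polyhedron $P\subset N$, each component of $N-P$ has finitely generated fundamental group. Then $N$ is tame.*

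**Theorem 1.3** (Jaco–Shalen [11, VI.1.6], Johannson [12]). *Let $W$ be a compact orientable irreducible 3-manifold with nonempty boundary. If a nontrivial element of $\pi_1(W)$ has nonabelian centralizer, then this centralizer is conjugate into $\pi_1(S)$ for a compact connected $\pi_1$-injective Seifert fibred submanifold $S\subset W$.*

The case of compressible boundary reduces to the usual one by cutting along discs, since a noncyclic centralizer in a free product is conjugate into a factor.

Finite generation requires some facts on transformation groups. For a homeomorphism $h$ of $\mathbb R^3$, define its *displacement at scale $R$* by
$$\delta_R(h)=\frac1R\max_{|x|\le R}|hx-x|.$$

**Theorem 1.4.**

1. (Pardon [19]) *A compact group of homeomorphisms of $\mathbb R^3$ is a Lie group.*
2. (Smith [22]; see also [1, Chapter III]) *The fixed set of an orientation-preserving homeomorphism of $\mathbb R^3$ of prime order is a properly embedded, possibly wild, line. The group $(\mathbb Z/2)^2$ cannot act freely on a manifold with the homology of a circle.*
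3. (Newman [17], Dress [3], together with part 1) *There is $\nu>0$ such that every nontrivial compact group of homeomorphisms of $\mathbb R^3$ contains, for each $R>0$, an element $a$ with $\delta_R(a)>\nu$.*

Section 2 contains the consequences of bounded dilatation. In Section 3 we show that each point far out in $\mathbb R^3/G$ lies on a short essential loop, and that short loops commute. This is in the spirit of the Margulis lemma. We use it to verify Tucker's condition. Section 4 proves finite generation by rescaling. That argument uses the short generators and critical scales familiar from work on Milnor's conjecture (see Pan [18]), and the construction of one-parameter subgroups from the solution of Hilbert's fifth problem. Section 5 completes the proofs.

We write $B(x,r)$ for a closed Euclidean ball. Three-manifolds carry their unique PL structures. Our reference for standard 3-manifold topology is Hempel [10].

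## 2 Displacement

From now on $G$ is a nontrivial group as in Theorem 5.1, and $p\colon\mathbb R^3\to N=\mathbb R^3/G$ is the projection. Since $N$ is covered by $\mathbb R^3$, it is aspherical and $P^2$-irreducible, and $G$ is torsion-free. We put $\|g\|=|g(0)|$. Only finitely many elements of $G$ have norm below a given bound.

### 2.1 An example

**Example 2.1.** Let $g(w,t)=(e^{2\pi i\theta}w,t+1)$ act on $\mathbb C\times\mathbb R$, with $\theta$ irrational. At a large scale $R$ the map $g$ hardly moves the origin, but $\delta_R(g)$ does not tend to zero. Suitable powers of $g$ do have small displacement. Under rescaling, $\langle g\rangle$ converges to $S^1\times\mathbb R$. The stabilizer of the origin in this limit is the group of rotations, and the orbit of the origin is their axis.

Both features have general counterparts, given in Lemmas 2.3 and 4.1.

### 2.2 Control at large scales

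The elements of $G$ are uniformly quasisymmetric [9, Chapter 11]. That is,
$$|gx-gy|\le\eta\Big(\frac{|x-y|}{|x-z|}\Big)\,|gx-gz|$$
for all $g\in G$ and $x\ne z$, where $\eta(t)=C\max(t^\alpha,t^{1/\alpha})$, $C\geq1$ and $0<\alpha\le1$. Put $L=2\eta(1)+1$ and $\omega=2L\eta$.

**Lemma 2.2.** *Let $g\in G$, $x\in\mathbb R^3$ and $r>0$ satisfy $|gx-x|\le r$. Then*

(a) *$g(B(x,r))\subset B(x,Lr)$;*

(b) *$|gy-gy'|\le r\,\omega(|y-y'|/r)$ for $y,y'\in B(x,r)$.*

*Proof.* For (a) we may assume $g\ne1$. Let $s$ be the maximum of $|gy-gx|$ on $B(x,r)$. If $|z-x|\ge r$, then $|gz-gx|\ge s/\eta(1)$. So if $s>2\eta(1)r$, then
$$B(x,r)\subset B(gx,2r)\subset g(B(x,r)).$$
Brouwer's theorem then gives a fixed point of $g^{-1}$, which is impossible. This proves (a).

For (b), choose $z\in B(x,r)$ with $|z-y|=r$. By (a) we have $|gy-gz|\le2Lr$. Now apply quasisymmetry at $y$. ∎

Applying (a) to $g$ at $0$, and to $g^{-1}$ at $g(0)$, we obtain
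$$\|gh\|\le L\max(\|g\|,\|h\|),\qquad \|g^{-1}\|\le(L+1)\|g\|.\tag{1}$$
Put $\kappa=\log_2L$. Splitting a product repeatedly in half gives
$$\|h_1\cdots h_n\|\le Ln^\kappa\max_j\|h_j\|.\tag{2}$$

**Lemma 2.3.** *For each $\varepsilon>0$ and all sufficiently large $R$, there is $h\in G-\{1\}$ with $\delta_R(h)\le\varepsilon$.*

*Proof.* Consider the maps $x\mapsto g(Rx)/R$ on $B(0,1)$, where $\|g\|\le R$. By Lemma 2.2 they lie in a compact family independent of $R$. The number of such $g$ tends to infinity with $R$.

Hence, given $t>0$, for large $R$ there are distinct $g_1,g_2$ of norm at most $R$ with $|g_1y-g_2y|\le tR$ on $B(0,R)$. The points $g_1y,g_2y$ lie in $B(0,LR)$. Apply Lemma 2.2(b) to $g_1^{-1}$ on $B(0,(L+1)R)$. This gives $\delta_R(g_1^{-1}g_2)\le(L+1)\omega(t)$, which is at most $\varepsilon$ for small $t$. ∎

### 2.3 Growth

The second half of the following proof is the usual capacity argument of Varopoulos [27].

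**Proposition 2.4.** *Every finitely generated subgroup of $G$ is virtually nilpotent. If $N$ is closed, then $G$ is virtually abelian.*

*Proof.* Choose $r_0>0$ such that the translates of $B_0=B(0,r_0)$ are disjoint. Let $R\ge1$ and $\|g\|\le R$. Apply Lemma 2.2(b) to $g^{-1}$ on $B(g(0),R)$. It shows that $g(B_0)$ contains the ball about $g(0)$ of radius $c_0R^{1-1/\alpha}$, for a constant $c_0\in(0,1)$. Comparing volumes, there are $O(R^{3/\alpha})$ elements of norm at most $R$. By (2), finitely generated subgroups have polynomial growth. They are therefore virtually nilpotent, by Gromov's theorem [7].

Suppose $N$ is closed, and let $\Sigma$ be a finite symmetric generating set of $G$. Put $d(g)=\max_{s\in\Sigma}|gs(0)-g(0)|$. By quasisymmetry, $g(B_0)$ contains $B(g(0),c_1d(g))$ for a constant $c_1>0$. These balls are disjoint. For $g\ne1$ the ball misses $0$, and so lies in $B(0,2\|g\|)$. Therefore
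$$\sum_{\|g\|<R}\frac{d(g)^3}{\max(1,\|g\|)^3}=O\Big(1+\int_{|x|\le2R}\frac{dx}{\max(1,|x|)^3}\Big)=O(\log R).$$

Let $u(g)=\max(0,1-\log^+\|g\|/\log R)$. This function has finite support, and $u(1)=1$. If $g,g'$ are adjacent in the Cayley graph and $\|g\|\le\|g'\|$, then
$$|u(g)-u(g')|\le\frac{d(g)}{\max(1,\|g\|)\log R},$$
and the left side vanishes if $\|g\|\ge R$. Thus $\|\nabla u\|_{\ell^3}\to0$ as $R\to\infty$.

A virtually nilpotent group which is not virtually abelian has growth of degree at least four. It then satisfies the Sobolev inequality $\|u\|_{\ell^{12}}\le C'\|\nabla u\|_{\ell^3}$ for finitely supported functions [2, 27]. Our functions violate this inequality. ∎

## 3 Tameness

Throughout this section $G$ preserves orientation and is isomorphic to $\mathbb Z$ or $\mathbb Z^2$. Thus $N$ is orientable and noncompact. A loop in a subset of $N$ is called *essential* if it is nontrivial in $\pi_1(N)=G$. Our goal is the following.

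**Proposition 3.1.** *For every compact polyhedron $P\subset N$, each component of $N-P$ has finitely generated fundamental group.*

### 3.1 Short loops

For $z\in N$ let $\rho(z)=\min\{|x|:p(x)=z\}$. This is a continuous proper function. A lift $x$ of $z$ is *minimal* if $|x|=\rho(z)$. Fix $c\in(0,1/2]$ with $2\omega(c/2)\le1/4$.

**Lemma 3.2.** *If $x$ is a minimal lift and $|x|=R>0$, then $\rho\circ p>R/4$ on $B(x,cR)$.*

*Proof.* Suppose $y\in B(x,cR)$ and $|gy|\le R/4$. Then $|gy-y|\le2R$. Lemma 2.2(b), applied on $B(y,2R)$, gives $|gx-gy|\le R/4$. Hence $|gx|\le R/2$, contradicting minimality. ∎

**Definition 3.3.** Let $\rho(z)=R>0$. A loop based at $z$ is *short* if, for every minimal lift $x$ of $z$, the lift of the loop starting at $x$ stays in $B(x,cR/L)$.

**Lemma 3.4.**

(a) *Any two short loops at $z$ lie in $\{\rho>\rho(z)/4\}$ and commute in its fundamental group.*

(b) *There is $R_1$ such that every $z_0$ with $\rho(z_0)\ge R_1$ has a neighbourhood $V$ and a continuous family of essential short loops $\ell_z$ based at the points $z\in V$.*

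*Proof.* (a) Let $x$ be a minimal lift of $z$, and let $R=|x|$. Lift the loops to paths $\sigma_j$ from $x$ to $h_jx$, where $h_j\in G$. The two products lift to $\sigma_1\cdot h_1\sigma_2$ and $\sigma_2\cdot h_2\sigma_1$. These paths have the same endpoints, because $G$ is abelian. By Lemma 2.2(a), with $r=cR/L$, both lie in $B(x,cR)$. They are homotopic in this ball, and Lemma 3.2 applies.

(b) Fix $\varepsilon\in(0,1)$ with $4\omega(\varepsilon/2)\le c/(2L)$. Let $x_0$ be a minimal lift of $z_0$, and let $R=|x_0|$. For large $R$, Lemma 2.3 gives $h\ne1$ with $\delta_{2R}(h)\le\varepsilon$.

Choose an open ball $B\subset B(0,2R)$ about $x_0$ on which $p$ is injective and $\rho\circ p\ge R/2$. Put $V=p(B)$. For $y\in B$, let $\ell_{p(y)}$ be the projection of the segment $[y,hy]$. This loop represents $h$, so it is essential.

A lift of this loop starting at a minimal lift has the form $g([y,hy])$ with $|gy|\le2R$. Then $|gy-y|\le4R$. By Lemma 2.2(b), the lift stays within distance $4R\,\omega(\varepsilon/2)\le cR/(2L)$ of $gy$. So the loop is short. ∎

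### 3.2 Centralizers

Let $C\subset N$ be a compact connected 3-submanifold such that $\pi_1(C)\to G$ is onto. Let $Y$ be a component of $N-C$.

No ball in $N$ contains $C$, so $Y$ is irreducible. It is also orientable and open, so it is aspherical. An open 3-manifold has the homotopy type of a 2-complex. Applying this to the covers of $Y$, we see that every subgroup $H$ of $\pi_1(Y)$ satisfies
$$H_3(H;\mathbb Z/2)=0,\qquad H_2(H;\mathbb Z)\text{ is free abelian}.\tag{3}$$

**Lemma 3.5.** *The centralizer in $\pi_1(Y)$ of an essential element $\gamma$ is abelian.*

*Proof.* Suppose that $a$ and $b$ commute with $\gamma$ but not with each other.

**Part 1: a Seifert submanifold.** Choose a compact connected submanifold $W\subset Y$ containing the three loops and the two commutation homotopies. Add to $W$ the components of $Y-W$ with compact closure in $Y$. Then $W$ is irreducible.

By Theorem 1.3, the subgroup $\langle\gamma,a,b\rangle$ of $\pi_1(W)$ is conjugate into $\pi_1(S)$ for a Seifert fibred submanifold $S\subset W$. In particular, the image of $\pi_1(S)$ in $\pi_1(Y)$ is nonabelian. Since $N$ is open, $\partial S\ne\emptyset$.

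**Part 2: the fibre is essential.** The mod 2 intersection pairing between surfaces and loops in $N$ vanishes. For $G=\mathbb Z$ this holds because $H_2(N;\mathbb Z/2)=0$. For $G=\mathbb Z^2$ it holds because $N$ has a compact core $T^2\times I$, by [20] and [10, Theorem 10.6].

So $N$ contains no one-sided Klein bottle, and the base orbifold of $S$ is orientable. The regular fibre $f$ is therefore central in $\pi_1(S)$. The quotient $\pi_1(S)/\langle f\rangle$ is a free product of cyclic groups, in which nontrivial elements have cyclic centralizers. If $\gamma$ had nontrivial image there, then $\langle\gamma,a,b\rangle$ would be a central extension of a cyclic group, and hence abelian. Thus $\gamma$ is a power of $f$, and $f$ is essential.

**Part 3: the boundary tori.** Let $T$ be a component of $\partial S$ which is compressible in $N$. By irreducibility, $T$ lies in a ball or bounds a solid torus $V_T$. The first case is impossible, since $T$ contains a fibre. Also, the fibre is not a meridian of $V_T$.

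If $V_T$ misses $C$, then it lies in $Y$. It cannot contain $S$, whose group has nonabelian image in $\pi_1(Y)$. In this case we add $V_T$ to $S$ and extend the fibration. We may therefore assume that every compressible boundary torus $T$ has $C\subset V_T$.

Some boundary torus is compressible, since otherwise $\pi_1(S)$ would inject into the abelian group $G$. The corresponding solid torus contains $C$, so $G$ is cyclic. Hence all boundary tori are compressible.

Those $V_T$ which do not contain $S$ are pairwise disjoint. Each contains $C$, so there is at most one. Exactly one $V_T$ does contain $S$: if there were none, or more than one, the union of $S$ and all the $V_T$ would be both compact and open in $N$. Call this solid torus $V_0$. Since $C\subset V_0-S$, we conclude that
$$V_0=S\cup V_1,$$
where $V_1$ is a solid torus containing $C$.

Extend the fibration over $V_1$. The groups $\pi_1(V_1)$ and $\pi_1(V_0)$ both map isomorphically onto $G$. So the core of $V_1$ is a fibre generating $\pi_1(V_0)$. A fibred solid torus has at most one singular fibre, and if it has one, its regular fibres are not generators. It follows that $S$ is $T^2\times I$. This contradicts the fact that $\pi_1(S)$ is nonabelian. ∎

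**Corollary 3.6.** *Commuting essential elements of $\pi_1(Y)$ have the same centralizer. The normalizer of the centralizer of an essential element is finitely generated.*

*Proof.* The first statement follows at once from Lemma 3.5.

Let $Z$ be such a centralizer. It maps nontrivially to the free abelian group $G$, so $Z\cong\mathbb Z\times Z'$. The group $Z'$ is a summand of $H_2(Z;\mathbb Z)$. By (3) it is free abelian of rank at most one. Thus $Z$ is $\mathbb Z$ or $\mathbb Z^2$.

The group $Z$ is its own centralizer, so its normalizer modulo $Z$ embeds in $\mathrm{Aut}(Z)$. An element of infinite order in this quotient would give a subgroup $\mathbb Z^2\rtimes\mathbb Z$, contrary to (3). The quotient is therefore a torsion subgroup of $GL_2(\mathbb Z)$, and so is finite. ∎

### 3.3 Short loops imply tameness

*Proof of Proposition 3.1.* Choose $C$ as above with $P$ in its interior. Now $C-P$ has finite homotopy type, and $\partial C$ has finitely many components. By van Kampen's theorem it suffices to show that $\pi_1(Y)$ is finitely generated for each component $Y$ of $N-C$.

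Choose a compact submanifold $D$ whose interior contains the set where
$$\rho\le\max\big(R_1,\,4\max_C\rho\big).$$
Let $U\subset Y$ be a component of the closure of $N-D$.

By Lemma 3.4, each $z\in U$ is the base point of an essential short loop, and all short loops at $z$ commute in $\pi_1(Y,z)$. By Corollary 3.6, the essential ones have a common centralizer $Z_z\subset\pi_1(Y,z)$.

Along a path in $U$ which stays in one of the neighbourhoods of Lemma 3.4(b), the family $\ell_z$ is a homotopy in $Y$. Change of base point along such a path therefore carries $Z_z$ to $Z_{z'}$. By subdivision, the same holds for every path in $U$. In particular, the image of $\pi_1(U,z)$ normalizes $Z_z$. By Corollary 3.6, this image lies in a finitely generated subgroup of $\pi_1(Y,z)$.

There are finitely many such $U$, and $Y\cap D$ has finite homotopy type. By van Kampen's theorem, $\pi_1(Y)$ is generated by finitely many elements together with one conjugate of the image of each $\pi_1(U)$. Hence it is finitely generated. ∎

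## 4 Finite generation

The group $\mathbb Z[1/2]$ acts freely and properly discontinuously on $\mathbb R^3$, with quotient the complement of a standard dyadic solenoid. We now show that such an action cannot be uniformly quasiconformal. In this section $G$ is abelian and preserves orientation, and $g\in G$ is a fixed nontrivial element.

### 4.1 Limit groups

Fix a nonprincipal ultrafilter. All limits in the index $i$ are taken along it.

Let $R_i\to\infty$. By (1), the sequences $(h_i)$ in $G$ with $\lim\|h_i\|/R_i<\infty$ form a group. For such a sequence, Lemma 2.2 shows that the maps $x\mapsto h_i(R_ix)/R_i$ converge locally uniformly. Denote the limit by $[h_i]$. Taking limits respects composition, so the limits form an abelian group $A$ of orientation-preserving homeomorphisms. We call $A$ the *limit group at the scales $R_i$*.

The estimates of Lemma 2.2 pass to $a\in A$ on the balls $B(0,r)$ with $r>|a(0)|$. Hence a subgroup of $A$ under which $0$ has bounded orbit has compact closure in $\mathrm{Homeo}(\mathbb R^3)$.

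Let $A_0$ be the closure of the stabilizer of $0$. It is a compact Lie group by Theorem 1.4(1), and it commutes with $A$. Let $A'\subset A$ be the subgroup of limits of the form $[g^{n_i}]$.

**Lemma 4.1.** *If $A_0\ne1$, then $A\cdot0=A'\cdot0$, and the identity component of $A_0$ is trivial or a circle.*

*Proof.* Let $a\in A_0$ have prime order, and let $F$ be its fixed line. Then $F$ contains $0$ and is invariant under $A$. So $A'\cdot0\subset A\cdot0\subset F$.

The orbit $A'\cdot0$ is the ultralimit of the sets $R_i^{-1}\langle g\rangle\cdot0$, and is therefore closed. Follow the points $g^k(0)/R_i$, $k=0,1,\dots$, until they first leave the unit ball. By Lemma 2.2(b), consecutive points are at distance at most $\omega(\|g\|/R_i)$, which tends to zero. These chains converge to a continuum in $A'\cdot0$ joining $0$ to the unit sphere.

So $A'\cdot0$ has nonempty interior in $F$. Being an orbit, it is open in $F$. Thus $A'\cdot0=A\cdot0=F$.

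It follows that all elements of prime order in $A_0$ have the same fixed line $F$. A subgroup $(\mathbb Z/2)^2$ would then act freely on $\mathbb R^3-F$, which has the homology of a circle by Alexander duality. Theorem 1.4(2) excludes this. Hence $A_0$ contains no two-dimensional torus. ∎

### 4.2 Rotations and new generators

By Lemma 4.1, no new generator of $G$ can appear at a scale where there is a rotation about the origin. The next proof shows that a rotation, once present, cannot die out at larger scales.

**Proposition 4.2.** *Suppose there are $u_i\in G$ and $s_i\to\infty$ with $\|u_i\|/s_i\to0$ and $\delta_{s_i}(u_i)>\nu$. Then $G$ is finitely generated.*

*Proof.* Assume that it is not. Let $H_i$ be the subgroup generated by $g$ and the elements of norm at most $s_i$. It is a proper subgroup. Choose $h_i\in G-H_i$ of least norm, and put $T_i=\|h_i\|>s_i$.

Put $\beta=1/(2\kappa)$, with $\kappa$ as in (2). For given $i$, call a scale $R$ *calm* if
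$$\delta_R(u_i^k)\le\nu\quad\text{for all integers }k\text{ with }|k|\le(R/\|u_i\|)^\beta.$$
We may assume $\|u_i\|\le s_i$, so $s_i$ is not calm. Hence we can choose $R_i\in[s_i,T_i]$ which is not calm, such that every $R$ with $2R_i\le R\le T_i$ is calm. Let $A$ be the limit group at the scales $R_i$.

Put $m_i=(R_i/\|u_i\|)^\beta$, so that $m_i\to\infty$. If $k_i=O(m_i)$, then (1) and (2) give
$$\|u_i^{k_i}\|=O\big(\sqrt{R_i\|u_i\|}\big)=o(R_i).$$
So $[u_i^{k_i}]\in A_0$. Since $R_i$ is not calm, one such limit is nontrivial. Lemma 4.1 therefore applies.

We claim that $T_i/R_i\to\infty$. Otherwise $[h_i]\in A$, and Lemma 4.1 gives $[h_i](0)=[g^{n_i}](0)$ for some $n_i$. Then $\|g^{-n_i}h_i\|/R_i\to0$. But $g^{-n_i}h_i\notin H_i$, so its norm is at least $T_i\ge R_i$. This proves the claim.

Consequently, for each $\lambda\ge2$, the scale $\lambda R_i$ is calm for almost all $i$. Passing to the limit,
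$$\delta_\lambda([u_i^{k_i}])\le\nu\qquad\text{whenever }\lambda\ge2\text{ and }\lim|k_i|/m_i<\lambda^\beta.\tag{4}$$

If $k_i/m_i\to0$, then (4) with $\lambda=2$ applies to every power of $[u_i^{k_i}]$. By Theorem 1.4(3), this element is trivial. We therefore have a well-defined nontrivial homomorphism
$$\varphi\colon\mathbb R\to A_0,\qquad\varphi(t)=[u_i^{k_i}]\quad\text{where }k_i/m_i\to t.$$

Let $a$ be an accumulation point of $\varphi(t)$ as $t\to0$. By (4), all powers of $a$ satisfy $\delta_2\le\nu$, so $a=1$. Since $A_0$ is compact, $\varphi$ is continuous.

By Lemma 4.1, the image of $\varphi$ is a circle. So it equals $\varphi([0,\tau])$ for some $\tau>0$. Choose $\lambda\ge2$ with $\lambda^\beta>\tau$. By (4), every element of this circle satisfies $\delta_\lambda\le\nu$. This contradicts Theorem 1.4(3). ∎

### 4.3 Locally cyclic groups

**Proposition 4.3.** *If $G$ is locally cyclic, then it is cyclic.*

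*Proof.* Suppose not. Then $G$ is not finitely generated, and there are distinct elements $w_i$ with $w_i^{q_i}=g$ and $q_i\ge2$. Let $v_i$ have the largest norm among the elements $w_i^k$ with $0\le k<q_i$. Put $R_i=\|v_i\|$. Then $R_i\ge\|w_i\|\to\infty$.

For $n\in\mathbb Z$ we can write $v_i^n=w_i^kg^m$ with $0\le k<q_i$ and $|m|\le|n|$. By (1), for each fixed $n$ we have $\|v_i^n\|\le LR_i$ when $i$ is large. So, in the limit group at the scales $R_i$, the element $v=[v_i]$ generates a subgroup with compact closure. This subgroup is nontrivial, because $|v(0)|=1$.

By Theorem 1.4(3), for every positive integer $j$ there is $n_j$ with $\delta_j(v^{n_j})>\nu$. For a suitable index $i\ge j$, the element $u_j=v_i^{n_j}$ and the scale $s_j=jR_i$ then satisfy
$$\delta_{s_j}(u_j)>\nu,\qquad\|u_j\|/s_j\le L/j.$$
Proposition 4.2 now shows that $G$ is finitely generated, a contradiction. ∎

## 5 Conjugacy

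### 5.1 Groups acting on $\mathbb R^3$

We return to an arbitrary group $G$ as in Section 2.

**Theorem 5.1.** *The group $G$ is topologically conjugate to a group of Euclidean isometries.*

*Proof.* It suffices to show that $N$ is homeomorphic to a complete flat manifold, since such a homeomorphism lifts to a conjugacy.

By Proposition 2.4, a finitely generated subgroup $H$ of $G$ is torsion-free and virtually nilpotent. If its Hirsch length is $k$, then $H_k(H;\mathbb Z/2)\ne0$. Since $\mathbb R^3/H$ is an aspherical 3-manifold, $k\le3$. Let $d$ be the largest Hirsch length which occurs.

**Case 1: $d=3$.** Some $\mathbb R^3/H$ is closed, so $N$ is closed. By Proposition 2.4, $G$ is a torsion-free finite extension of $\mathbb Z^3$. It is thus the fundamental group of a closed flat 3-manifold. That manifold is homeomorphic to $N$, by Scott's rigidity theorem for Seifert manifolds [21] in the orientable case, and by Heil's extension of Waldhausen's theorem [8] otherwise.

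**Case 2: $d\le2$.** Now every nontrivial finitely generated subgroup is $\mathbb Z$, $\mathbb Z^2$ or the Klein bottle group. We first show that $G$ is finitely generated.

If $d=1$, apply Proposition 4.3 to the orientation-preserving subgroup, which has index at most two.

If $d=2$, then $G$ is a directed union of torus and Klein bottle groups, with inclusions of finite index. Their orientation characters, as surface groups, agree. So $G$ has a subgroup $G'$ of index at most two which is a directed union of copies of $\mathbb Z^2$. The group $H_2(G';\mathbb Z)$ is the direct limit of copies of $\mathbb Z$ under multiplication by the indices. It is free abelian, because $\mathbb R^3/G'$ is an open aspherical 3-manifold. Hence the union stabilizes, and $G'\cong\mathbb Z^2$.

In either case $G$ has an orientation-preserving subgroup $G^+$ of finite index which is isomorphic to $\mathbb Z$ or $\mathbb Z^2$. Let $P\subset N$ be a compact polyhedron, and let $P^+$ be its preimage in $N^+=\mathbb R^3/G^+$. Each component of $N-P$ is finitely covered by a component of $N^+-P^+$. By Proposition 3.1, its fundamental group is finitely generated. Theorem 1.2 shows that $N$ is the interior of a compact $P^2$-irreducible manifold $M$.

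If $d=1$, then $M$ is a solid torus or a solid Klein bottle [10, Theorem 5.2]. If $d=2$, then $M$ is an $I$-bundle over a torus or a Klein bottle [10, Theorem 10.6]. The interior of each of these manifolds carries a complete flat metric. ∎

### 5.2 Applications

**Corollary 5.2.** *A parabolic element $g$ of a discrete quasiconformal group of $S^3$ is topologically conjugate to a translation if it preserves orientation, and to a glide reflection otherwise.*

*Proof.* Move the limit point of $\langle g\rangle$ to $\infty$. Then $\langle g\rangle$ acts freely and properly discontinuously on $\mathbb R^3$. By the proof above, the quotient is an open solid torus or solid Klein bottle. So $g$ is conjugate to $(x,y,t)\mapsto(x,\pm y,t+1)$. The conjugacy extends to $S^3$. ∎

**Corollary 5.3.** *A torsion-free elementary discrete quasiconformal group of $S^3$ is topologically conjugate to a Möbius group.*

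*Proof.* With no limit point the group is trivial. With one limit point, Theorem 5.1 applies.

With two limit points the group is torsion-free and virtually cyclic, and so is $\mathbb Z$. The quotient of the complement of the two points is a closed 3-manifold with fundamental group $\mathbb Z$, covered by $S^2\times\mathbb R$. It is therefore an $S^2$-bundle over the circle [10, Theorem 5.2]. So the action is conjugate to the one generated by $x\mapsto2x$ or $x\mapsto-2x$ on $\mathbb R^3-\{0\}$. The conjugacy extends over the two ends. ∎

**Corollary 5.4.** *A Riemannian 3-manifold whose universal cover is quasiconformally equivalent to Euclidean space is diffeomorphic to a complete flat manifold.*

*Proof.* A $K$-quasiconformal equivalence turns the deck group into a group of $K^2$-quasiconformal maps of $\mathbb R^3$. Apply Theorem 5.1 and the uniqueness of smooth structures in dimension three. ∎
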